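\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\class}{\mathcal{C}}
\DeclareMathOperator{\BS}{BS}

\begin{document}

\title[Graphs of free groups up to quasiisometry]{Quasiisometric classification of graphs of free groups with cyclic edge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to quasiisometry the fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups. There is no hyperbolicity assumption and no restriction on Baumslag--Solitar subgroups.

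The main step is a classification of generalized Baumslag--Solitar groups relative to a colored family of parallel lines, some of which must be mapped isometrically. In the non-amenable case the colors and scales of these lines matter but their multiplicities do not. In the solvable case the multiplicities matter up to a common unit of $\Z[1/n]$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\class$ be the class of fundamental groups of finite graphs of groups whose vertex groups are finitely generated and free and whose edge groups are cyclic. It contains surface groups, Baumslag--Solitar groups, and every cyclic amalgam or HNN extension of finitely generated free groups. Its members need not be hyperbolic, CAT(0), or residually finite.

\begin{question}\label{q:main}
When are two groups in $\class$ quasiisometric?
\end{question}

The answer is known for hyperbolic groups, and at the opposite extreme, when all vertex groups are cyclic. A general member of $\class$ is assembled from pieces of both kinds, and the pieces constrain each other. A free vertex group can force every quasiisometry to be an isometry along certain lines. If these lines lie in a Baumslag--Solitar subgroup, then most quasiisometries of that subgroup become unusable. We determine exactly what remains, and answer Question~\ref{q:main} for the whole class.

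\subsection{Background}

Papasoglu and Whyte \cite{PW02} reduce the question to one-ended groups.

A \emph{generalized Baumslag--Solitar (GBS) group} is the fundamental group of a finite graph of infinite cyclic groups. Farb and Mosher \cite{FM98} prove that $\BS(1,n)$ and $\BS(1,n')$, for $n,n'\geq 2$, are quasiisometric exactly when $n$ and $n'$ have a common power. Whyte \cite{Why01} proves that a non-solvable GBS group is quasiisometric to $F_2\times\Z$ or to $\BS(2,3)$.

Papasoglu \cite{Pap05} shows that quasiisometries respect JSJ decompositions. Cashen and Martin \cite{CM17} extract invariants from the JSJ tree of cylinders and show that they classify the one-ended hyperbolic groups in $\class$. This extends Malone's classification of geometric amalgams of free groups \cite{Mal10}, and relies on the rigidity of line patterns due to Cashen and Macura \cite{CMac11}.

Shepherd and Woodhouse \cite{SW22} treat one-ended groups that are hyperbolic relative to virtually abelian subgroups and have no hanging vertices. They prove that for these groups quasiisometry implies commensurability. Outside $\class$, Margolis \cite{Mar20} adapts the method of Cashen and Martin to the product cylinders of right-angled Artin groups.

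\subsection{Summary of the main results}

Let $G\in\class$ be one-ended, and neither a surface group nor a GBS group. Each edge of its JSJ tree of cylinders joins a \emph{cylinder vertex}, whose stabilizer is a GBS group, to a \emph{rigid} or \emph{hanging} vertex, whose stabilizer is free. A \emph{line} is an edge together with a generator of its cyclic stabilizer. There are finitely many orbits of lines.

Once these orbits are colored, each cylinder has a \emph{profile}. It records the quasiisometry type of the cylinder, the colors that occur in it, and the relative scales of the lines leading to rigid vertices. Multiplicities are recorded according to the type:
\begin{itemize}
\item exactly, if the cylinder is cyclic;
\item up to a common rational factor, if it is virtually $\Z^2$;
\item up to a common unit of $\Z[1/n]$, and only for lines leading to rigid vertices, if it is virtually $\BS(1,n)$ with $n\geq2$;
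\item not at all, if it is non-amenable.
\end{itemize}
A coloring of the lines of two groups is \emph{compatible} if equally colored lines see matching profiles at one end and matching free vertices at the other. The precise conditions are in Section~\ref{sec:invariants}.

\begin{theorem}\label{thm:main}
Let $G,G'\in\class$ be one-ended, and neither surface groups nor GBS groups. Then $G$ and $G'$ are quasiisometric if and only if their lines admit a compatible coloring.
\end{theorem}

Only one coloring has to be tested, and it is obtained by finitely many refinements; see Corollary~\ref{cor:refine}. The new invariants already appear in amalgams with a single edge. Write $\BS(p,r)=\langle a,t\mid ta^pt^{-1}=a^r\rangle$.

\begin{corollary}\label{cor:examples}
Fix an element $w$ of a finitely generated free group $F$ that is not a proper power. For $1\leq p<r$ and $q\geq1$ let
\[G(p,r,q):=\BS(p,r)*_{a^q=w}F.\]
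\begin{enumerate}
\item Suppose the line pattern of $w$ is rigid. Then $G(p,r,q)$ and $G(p',r',q')$ are quasiisometric if and only if $r/p=r'/p'$ and either $p,p'>1$, or $p=p'=1$ and $q/q'$ is a unit of $\Z[1/r]$.
\item Suppose $F=\langle x,y\rangle$ and $w=[x,y]$. Then they are quasiisometric if and only if $\BS(p,r)$ and $\BS(p',r')$ are.
\end{enumerate}
\end{corollary}

Generic words have rigid line patterns \cite{CMan15}. Thus, attaching one generic free group splits the quasiisometry class of $\BS(2,3)$ into infinitely many classes.

\subsection{Comparison to Cashen--Martin}

We keep the framework of \cite{CM17}: decorate the tree of cylinders, and glue quasiisometries of vertex spaces along it. For cyclic cylinders our profile is a reformulation of their invariants. A cyclic cylinder contains finitely many lines, and any bijection between two finite sets is a quasiisometry. The other cylinders contain infinitely many lines, possibly with a dense set of scales. We need a bijection of lines that is a quasiisometry and also preserves scales \emph{exactly}, whereas the maps of \cite{FM98,Why01} preserve them only up to a bounded factor. Proposition~\ref{prop:cylinders} says when such a bijection exists.

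\section{Preliminaries}\label{sec:prelim}

The material in this section is known. A family of bounds or of quasiisometries is \emph{uniform} if one set of constants works for the entire family. Objects belonging to a second group $G'$ carry primes. A \emph{half-tree} of a tree is a component of the complement of an open edge. Its \emph{root} is the endpoint of that edge that it contains.

\subsection{Trees of cylinders}

Groups in $\class$ are torsion-free and finitely presented, and their Grushko factors belong to $\class$. By \cite{PW02}, two of them are quasiisometric exactly when they have the same number of ends and the same set of quasiisometry types of one-ended factors.

A one-ended $G\in\class$ splits over $\Z$. Unless it is a closed surface group, its cyclic JSJ tree is nontrivial; see \cite{GL17} for JSJ theory. Each vertex group of that tree is free. Indeed, it is either elliptic in the defining splitting of $G$, or the fundamental group of a compact surface with boundary.

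A \emph{cylinder} is a maximal subtree whose edges have commensurable stabilizers. The \emph{tree of cylinders} $T$ has a \emph{cylinder vertex} for each cylinder and a \emph{free vertex} for each vertex lying in at least two cylinders. Adjacency is given by containment. The stabilizer of a cylinder acts on it cocompactly with infinite cyclic stabilizers, so it is a GBS group. The stabilizer of an edge of $T$ is a maximal cyclic subgroup of the adjacent free vertex group.

Choose equivariantly, for each vertex and edge of $T$, an orbit of its stabilizer in $G$. These are the \emph{vertex spaces} and \emph{edge spaces}. Each carries the word metric of its own stabilizer.

\begin{theorem}[\cite{Pap05}, see {\cite[Section~2]{CM17}}]\label{thm:jsj}
A quasiisometry between finitely presented one-ended groups that are not commensurable to surface groups induces an isomorphism of their JSJ trees of cylinders, preserving cylinder vertices. It takes each vertex or edge space to within uniform Hausdorff distance of the corresponding one, and induces uniform quasiisometries between them.
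\end{theorem}

\begin{proposition}[{\cite[Corollary~2.16]{CM17}}]\label{prop:glue}
Suppose we are given an isomorphism $T\to T'$ and uniform quasiisometries between corresponding vertex spaces. Suppose that for each edge, the maps at its two endpoints take its edge space uniformly Hausdorff close to the corresponding edge space, and agree on it up to uniform error. Then $G$ and $G'$ are quasiisometric.
\end{proposition}

The tree $T$ is a point exactly when $G$ is a GBS group. By Theorem~\ref{thm:jsj} and the quasiisometric rigidity of surface groups, the groups of Theorem~\ref{thm:main} are not quasiisometric to surface groups or GBS groups. So Theorem~\ref{thm:main} is all that is needed to finish Question~\ref{q:main}. From now on $G$ and $G'$ satisfy its hypotheses.

A \emph{line} $\ell$ is an edge of $T$ together with a generator $z_\ell$ of its stabilizer. We identify $\ell$ with its edge space, oriented by $z_\ell$. A quasiisometry between vertex spaces is \emph{marked} if it takes the incident lines bijectively to the incident lines, up to uniform Hausdorff distance. The image of a line is given the induced orientation.

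\subsection{Free vertices}

The lines at a free vertex form a \emph{line pattern} in its stabilizer $F$. The \emph{decomposition space} is the quotient of $\partial F$ that identifies the two ends of each line.

We call the vertex \emph{hanging} if the pattern is the boundary of the universal cover of a compact hyperbolic surface with geodesic boundary. This includes the pair of pants. The decomposition space is then a circle. A line at the vertex determines an orientation of the circle and of the universal cover, and hence an orientation of every boundary component. Marked quasiisometries respect these orientations, because they induce homeomorphisms of the circles.

The remaining free vertices are \emph{rigid}. Their stabilizers have no free or cyclic splitting relative to the pattern.

\begin{theorem}[\cite{CMac11,Cas16}]\label{thm:rigid}
Suppose a non-abelian finitely generated free group $F$ has no free or cyclic splitting relative to a line pattern, and that the pattern is not that of a pair of pants. Then the decomposition space has no cut pair. Moreover, there is a quasiisometry from $F$ to a locally finite tree without leaves that conjugates every pattern preserving quasiisometry of $F$ to within finite distance of an isometry.
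\end{theorem}

We call such a pattern \emph{rigid} and such a tree a \emph{model}. Fix one model for each class of rigid vertices under marked quasiisometry. Every marked quasiisometry between rigid vertices is then at finite distance from an isometry of models. There is none between a rigid vertex and a hanging vertex, since a circle has cut pairs.

A line is \emph{rigid} or \emph{hanging} according to its free vertex. If $\ell$ is rigid, let $|\ell|$ be the translation length of $z_\ell$ on the model. If $\ell$ is hanging, let $|\ell|:=1$. Parametrize $\ell$ so that $z_\ell$ translates by $|\ell|$.

A marked quasiisometry has \emph{slope} $\sigma$ on a line if its restriction to that line is at finite distance from a map $t\mapsto\sigma t+b$. It is \emph{affine} if it has a slope on every line and these distances are uniform. An isometry of models that matches the patterns is affine, with all slopes equal to $1$.

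\subsection{Cylinder vertices}\label{sec:cylinders}

Fix a line $\ell$, and let $C$ be the stabilizer of its cylinder vertex. Let $Y$ be a minimal $C$--invariant subtree of the cylinder. It is locally finite. The group $C$ acts on $\R$ by affine maps so that nontrivial elliptic elements act by nontrivial translations: send the generators of the vertex groups to translations and the stable letters to dilations. Normalize the action so that $z_\ell$ translates by $|\ell|$.

Let $\Delta\colon C\to\Q^\times$ be the linear part, and let $H$ be the subgroup of index at most $2$ on which $\Delta$ is positive. For a line $m$ at this vertex let $\tau(m)$ be the amount by which $z_m$ translates. Define
\[P=P(\ell):=\{m\mid\tau(m)>0\},\qquad s(m):=\tau(m)/|m|.\]
The set $P$ contains one orientation of each incident edge and consists of finitely many $H$--orbits. We call $s(m)$ the \emph{scale} of $m$. It satisfies $s(\ell)=1$ and $s(gm)=\Delta(g)s(m)$ for $g\in H$.

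Place each $m\in P$, equivariantly, at a vertex of $Y$ fixed by $z_m$. Boundedly many lines are placed at each vertex. Make $P$ into a connected graph quasiisometric to $Y$ by joining lines that lie within a suitable fixed distance. Give $P\times\R$ the path metric in which $\{m\}\times\R$ has length element $|dt|/s(m)$, and in which $(m,t)$ is joined to $(\tilde m,t)$ by a unit edge whenever $m$ and $\tilde m$ are adjacent. Then $H$ acts on $P\times\R$ properly and coboundedly by isometries, so we use it as the vertex space; compare \cite{Why01}. The line $m$ becomes $\{m\}\times\R$, parametrized by arc length. The Hausdorff distance between two lines is their distance in the graph $P$.

There are five \emph{types} of cylinder.
\begin{description}
\item[Cyclic] $Y$ is a point, so $C\cong\Z$.
\item[Euclidean] $Y$ is a bi-infinite geodesic. Then $\Delta(H)=\{1\}$.
\item[Solvable] $Y$ has infinitely many ends and $C$ fixes one of them. Then $H\cong\BS(1,n)$ for some $n\geq2$, and $\Delta(H)=n^\Z$.
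\item[Product] $Y$ has infinitely many ends, none is fixed, and $\Delta(H)=\{1\}$.
\item[Warped] $Y$ has infinitely many ends, none is fixed, and $\Delta(H)\neq\{1\}$.
\end{description}
The group $C$ is amenable exactly in the first three cases. For these we define a subgroup $A<\R$. In the Euclidean case $A:=\Q|\ell|$. In the cyclic and solvable cases $A$ is the group of translations induced by $H$, so it is isomorphic to $\Z$ or $\Z[1/n]$, respectively.

\section{The invariants}\label{sec:invariants}

A \emph{coloring} assigns a color to each line of $G$ and of $G'$. We require it to be constant on orbits, and to use different colors for rigid and hanging lines.

Fix a coloring and a line $\ell$. The \emph{label} of a hanging line $m\in P(\ell)$ is its color. The \emph{label} of a rigid line $m\in P(\ell)$ is the pair consisting of its color and $s(m)$. For $\kappa>0$, the label $\kappa\lambda$ is obtained from $\lambda$ by multiplying the scale, if there is one, by $\kappa$. Let $P_\lambda\subset P$ be the set of lines with label $\lambda$.

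A label is \emph{weighted} if the cylinder is cyclic or Euclidean, or if the cylinder is solvable and the label is rigid. In these cases $P_\lambda$ consists of finitely many orbits of $\ker\Delta$. Choose representatives $m_1,\dots,m_k$ and define the \emph{weight}
\[\omega(\lambda):=\tau(m_1)+\dots+\tau(m_k)\in A.\]

\begin{definition}\label{def:profile}
Lines $\ell$ and $\ell'$ of the same color have \emph{matching profiles} if the following hold.
\begin{enumerate}
\item\label{item:type} Their cylinders have the same type. In the solvable case, $n$ and $n'$ have a common power.
\item\label{item:labels} There is $\kappa>0$, equal to $1$ if $\ell$ is rigid, such that $\lambda\mapsto\kappa\lambda$ is a bijection from the labels occurring in $P(\ell)$ to those occurring in $P(\ell')$.
\item\label{item:weights} If the cylinders are amenable, then for this $\kappa$ there is $u>0$ such that $uA=A'$ and $\omega'(\kappa\lambda)=u\,\omega(\lambda)$ for every weighted label $\lambda$.
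\end{enumerate}
\end{definition}

These conditions involve a finite amount of data. The labels form finitely many $\Delta(H)$--orbits, and $\omega(\delta\lambda)=\delta\,\omega(\lambda)$ for $\delta\in\Delta(H)$.

\begin{definition}\label{def:free}
Lines $\ell$ and $\ell'$ of the same color have \emph{matching free vertices} if one of the following holds.
\begin{itemize}
\item They are rigid, and some isometry of models takes pattern to pattern, preserves colors, and takes $\ell$ to $\ell'$.
\item They are hanging, and when the two universal covers are oriented by $\ell$ and $\ell'$, the same set of colors occurs on their oriented boundaries.
\end{itemize}
\end{definition}

\begin{definition}\label{def:compatible}
A coloring is \emph{compatible} if some line of $G$ has the same color as a line of $G'$, and every such pair has matching profiles and matching free vertices.
\end{definition}

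\section{Constructing quasiisometries of trees}\label{sec:trees}

We need three constructions. The first improves a coarse correspondence to a bijection. The second controls a vector valued height. The third controls slopes on the boundary of a surface.

\subsection{Bijections}

Let $Y$ be a tree of bounded degree with a base vertex, so that it makes sense to speak of descendants. Let $Z$ be a set whose elements are placed at vertices of $Y$, boundedly many at each. We say that $Z$ \emph{expands} if there is $R$ with the following property: for every $k$, each vertex occupied by $Z$ has at least $2^k$ descendants that are within $kR$ of it and within $R$ of $Z$. The next lemma is Whyte's matching argument \cite{Why99}.

\begin{lemma}\label{lem:hall}
Suppose $Z$ and $Z'$ expand in $Y$ and $Y'$, and that a quasiisometry $f\colon Y\to Y'$ takes $Z$ to within finite Hausdorff distance of $Z'$. Then there is a bijection $Z\to Z'$ whose distance from $f$ is bounded in terms of the constants in the hypotheses.
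\end{lemma}

\begin{proof}
A vertex has at most $kR+1$ ancestors within distance $kR$. Hence every finite $S\subset Z$ has at least $c2^k|S|/(kR+1)$ elements of $Z$ within distance $(k+1)R$, where $c>0$ does not depend on $k$ or $S$. There is a boundedly finite-to-one map $Z\to Z'$ at bounded distance from $f$. Taking $k$ large, we find $r$ such that every finite $S\subset Z$ has at least $|S|$ elements of $Z'$ within distance $r$ of $f(S)$. Hall's theorem gives an injection $Z\to Z'$ close to $f$. In the same way there is an injection $Z'\to Z$ close to a coarse inverse of $f$. The Schr\"oder--Bernstein construction combines them into the required bijection.
\end{proof}

\subsection{Trees with heights}

Let $M$ be a finite dimensional normed space and $Y$ an infinite tree of bounded degree. Let $h\colon Y\to M$ be Lipschitz. The \emph{height} $h(B)$ of a half-tree $B$ is the value of $h$ at its root. We say $(Y,h)$ is \emph{folded} if there is $R$ such that every half-tree $B$ has the following properties.
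\begin{enumerate}[(a)]
\item\label{item:split} It contains two disjoint half-trees of height exactly $h(B)$ whose roots are within $R$ of the root of $B$.
\item\label{item:steer} For each $v\in M$ it contains a half-tree $B_1$ with $\|h(B_1)-v\|\leq R$, such that the path between the two roots has length at most $R(1+\|v-h(B)\|)$ and has heights within $R$ of the segment $[h(B),v]$.
\end{enumerate}
The term and the idea come from Whyte, who proves results of the following kind in \cite{Why01,Why10}. We prove the version that we need.

\begin{lemma}\label{lem:folded}
If $(Y,h)$ and $(Y',h')$ are folded over the same space $M$, then there is a quasiisometry $f\colon Y\to Y'$ such that $h'\circ f-h$ is bounded.
\end{lemma}

\begin{proof}
Suppose we pass from a half-tree to finitely many disjoint half-trees inside it. What is left consists of finitely many vertices on the paths from the old root to the new ones, which we say are \emph{removed}, and finitely many half-trees hanging from these vertices, which we call \emph{offcuts}.

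A \emph{cell} consists of two half-trees $B\subset Y$ and $B'\subset Y'$ with $\|h(B)-h'(B')\|\leq R$, called its \emph{carriers}, and finitely many further half-trees of $Y$ and $Y'$, called its \emph{passengers}. All of these are pairwise disjoint. The height of the cell is $h(B)$. We use two operations. The constants $K_0$ and $C_0$ below depend only on the two folded trees.

\emph{Splitting.} Apply \ref{item:split} to both carriers. This gives the carriers of two cells of the same height as the original. Share the old passengers and the offcuts between them as evenly as possible. There are at most $K_0$ offcuts, and their heights are within $C_0$ of the height of the cell.

\emph{Discharging a passenger $E$.} Apply \ref{item:split} to the carrier in the tree that does not contain $E$. Keep one of the two resulting half-trees as carrier. Inside the other, use \ref{item:steer} to find a half-tree whose height is within $R$ of that of $E$. This half-tree and $E$ become the carriers of a new cell. The offcuts have heights within $C_0$ of the segment between the heights of the old and new cells. Give each offcut to whichever of the two cells is nearer in height. If the height of $E$ was within $D$ of that of the old cell, then there are at most $K_1=K_1(D)$ offcuts, and the height of each is within $(D+R)/2+C_0$ of that of the cell receiving it.

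By \ref{item:steer} there is an initial cell whose two passengers are the half-trees complementary to its carriers. Choose $D\geq R+2C_0$ so that their heights are within $D$ of the height of this cell. Let $K:=K_0+2$. Call a cell \emph{good} if it has at most $K$ passengers, all with heights within $D$ of its own.

Perform the following \emph{round} on a good cell. First discharge each of its original passengers. This gives at most $K+1$ cells, each with at most $KK_1$ passengers. Then split all the cells $k$ times. Splitting a cell with $x$ passengers gives cells with at most $\lceil(x+K_0)/2\rceil$ passengers. So there is a fixed $k\geq1$ for which all the resulting cells are good. Call them the \emph{children} of the original cell. Repeating, starting from the initial cell, we obtain a rooted tree $W$ of good cells.

A round consists of boundedly many operations of bounded size, and it removes the root of every half-tree of the cell. Therefore each vertex of $Y$ is removed in the round of exactly one cell. This defines a surjection $\pi\colon Y\to W$. Adjacent vertices are removed in the same round or in the rounds of a parent and a child, so $\pi$ is Lipschitz.

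The half-trees of $Y$ belonging to a given child all lie at bounded depth in a single half-tree of its parent. Hence the roots in $Y$ of any one cell form a set of uniformly bounded diameter. It follows that $\pi$ has uniformly bounded fibers and that adjacent cells have uniformly close fibers. Thus $\pi$ is a quasiisometry, and $h(y)$ is uniformly close to the height of $\pi(y)$. The same is true of $\pi'\colon Y'\to W$. Compose $\pi$ with a coarse inverse of $\pi'$.
\end{proof}

\subsection{Surfaces}

The next lemma is a variant of a theorem of Behrstock and Neumann \cite{BN08} and its refinements in \cite{Mal10,CM17}. We include a proof because our slopes may depend arbitrarily on pairs of lines.

\begin{lemma}\label{lem:surface}
Let $\ell$ and $\ell'$ be hanging lines with matching free vertices, and orient the boundary components by $\ell$ and $\ell'$. Let $L\geq1$. Choose $\sigma(m,m')\in[1/L,L]$ for each pair of equally colored boundary lines, and choose an affine map $\theta\colon\ell\to\ell'$ with slope in $[1/L,L]$.

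Then there is an affine marked quasiisometry between the two free vertices that preserves the colors of the oriented boundary lines, agrees with $\theta$ on $\ell$ up to bounded error, and has slope $\sigma(m,m')$ on every other boundary line $m$, where $m'$ is its image. All constants depend only on $L$ and the two colored surfaces.
\end{lemma}

\begin{proof}
Replace each surface by the universal cover of a trivalent spine. This is a planar tree, and we call its boundary lines \emph{faces}. Each edge lies in two faces, two faces share at most one edge, and the faces are cyclically ordered. Measuring faces by edges changes slopes by bounded factors, so enlarge $L$ accordingly.

Every half-tree contains faces of every boundary color, and there are finitely many orbits of half-trees. So there is $K_0$ such that, in any half-tree, any sequence of at most $L+1$ boundary colors is realized in order by faces within $K_0$ of the root. Let $K:=2K_0+2$. Below, `bounded' means bounded in terms of $K$ and $L$.

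A \emph{gap} is the set of faces strictly between two given faces. Its \emph{frontier} consists of the edges with exactly one face in the gap. The frontier is a bi-infinite geodesic made of a ray of each of the two faces and a \emph{bridge} between them. The set of faces other than $\ell$ also counts as a gap, with frontier $\ell$ and any point as bridge.

Suppose, inductively, that we have paired two gaps whose frontiers $\gamma$ and $\gamma'$ have bridges of length at most $K$. Suppose we also have a map $\theta_\gamma\colon\gamma\to\gamma'$ that, up to bounded error, takes bridge to bridge and is affine on both rays with slopes in $[1/L,L]$. The induction starts with $\theta$.

The faces in the gap that contain an edge of $\gamma$ form a bi-infinite sequence. Away from the bridge there is one for each edge. The same holds for $\gamma'$. Starting from the bridges and following the slopes, cut both sequences into blocks of between $1$ and $L+1$ consecutive faces, so that $\theta_\gamma$ takes the position of the $i$th block boundedly close to that of the $i$th block.

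Consecutive faces in these sequences enclose a half-tree hanging from the frontier. Append to the $i$th block of $\gamma$ faces in the following half-tree that have the colors of the $i$th block of $\gamma'$. Prepend to the $i$th block of $\gamma'$ faces in the preceding half-tree that have the original colors of the $i$th block of $\gamma$. Choose all of them within $K_0$ of the roots. We obtain two \emph{chains} $(m_j)$ and $(m'_j)$ of faces with the same sequence of colors. Consecutive faces in a chain are at distance at most $K$.

Let $\theta_{m_j}\colon m_j\to m_j'$ be the affine map of the prescribed slope that takes a point closest to $\gamma$ to a point closest to $\gamma'$. Near that point it agrees with $\theta_\gamma$ up to bounded error. Pair the gap between $m_j$ and $m_{j+1}$, with frontier $\gamma_j$, with the gap between $m'_j$ and $m'_{j+1}$. The new bridges are boundedly close to the chosen closest points. Hence $\theta_{m_j}$ and $\theta_{m_{j+1}}$ define a map $\theta_{\gamma_j}$ satisfying the inductive hypothesis, with an error that does not depend on the error at the previous stage.

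A face in the gap of $\gamma_j$ is strictly closer to $\gamma_j$ than to $\gamma$. Thus every face other than $\ell$ and $\ell'$, in either tree, eventually appears in a chain. We obtain a color preserving bijection of faces and a map $\theta_m$ on each face $m$, where $\theta_\ell:=\theta$.

It remains to check that the maps of the two faces containing an edge $e$ agree at $e$ up to bounded error. This holds by construction if $e\subset\ell$. Otherwise, let $\gamma$ be the frontier of the last gap containing both faces. Each of the two faces either belongs to the chain of $\gamma$, or meets some $\gamma_j$ in $e$ and so belongs to the chain of $\gamma_j$. If $e$ is boundedly close to $\gamma$, then both maps send $e$ boundedly close to the $\theta_\gamma$--image of the nearest point of $\gamma$. If not, then $e$ lies on no bridge and on exactly one $m_j$. The other face then meets $\gamma_{j-1}$ or $\gamma_j$ in $e$, so its map agrees there with $\theta_{m_j}$ up to bounded error.

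Thus the maps $\theta_m$ combine to a coarsely Lipschitz map. By symmetry, so do their inverses, and these give a coarse inverse.
\end{proof}

\section{Quasiisometries between cylinders}\label{sec:classify}

\begin{proposition}\label{prop:cylinders}
For lines $\ell$ and $\ell'$ of the same color, the following are equivalent.
\begin{enumerate}[(i)]
\item\label{item:match} They have matching profiles.
\item\label{item:map} There is a marked quasiisometry between their cylinder vertices that takes $\ell$ to $\ell'$, induces a color preserving bijection $P(\ell)\to P(\ell')$, and has slope $1$ on all rigid lines.
\end{enumerate}
When they hold, the map in \ref{item:map} can be chosen to be affine.
\end{proposition}

We first explain what the weights count, and then prove the two implications. Write $P=P(\ell)$ and $P'=P(\ell')$.

\subsection{Counting lines}\label{sec:count}

In a cyclic cylinder let $\alpha$ be the positive generator of $A$. The orbit of $m$ has $\tau(m)/\alpha$ elements, so $|P_\lambda|=\omega(\lambda)/\alpha$.

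In a Euclidean cylinder let $H_0$ be the kernel of the action of $H$ on $Y$. The orbit of a vertex $y$ has density proportional to $1/[H_y:H_0]$ in $Y$. If $m$ is placed at $y$, then $[H_y:\langle z_m\rangle]$ lines of its orbit are placed there. The product of these two numbers is proportional to $\tau(m)$. So $P_\lambda$ is periodic in $Y$, and its density is $\omega(\lambda)$ times a constant independent of $\lambda$.

In a solvable cylinder, rescale $A$ and the weights so that $A=\Z[1/n]$. This does not affect whether condition \eqref{item:weights} of Definition~\ref{def:profile} holds. Let $\Q_n:=\prod_{p\mid n}\Q_p$ and $\Z_n:=\prod_{p\mid n}\Z_p$. Let $\mu$ be the Haar measure on $\Q_n$ with $\mu(\Z_n)=1$. We may take $Y$ to be the standard tree of $\BS(1,n)$, whose vertices are the balls $b+n^k\Z_n$. Such a ball has measure $n^{-k}$ and stabilizer $n^k\Z<A$. If $m$ is placed there, then $s(m)$ is within a bounded factor of $n^k$, and $\tau(m)/n^k$ lines of the $A$--orbit of $m$ are placed at each ball of that size. Consequently,
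\begin{equation}\label{eq:count}
\#\{m\in P_\lambda\mid\text{the ball of $m$ lies in }U\}=\omega(\lambda)\,\mu(U)
\end{equation}
whenever $\lambda$ is rigid and $U$ is a compact open set that either contains or misses the ball of each line of $P_\lambda$.

\subsection{Obstructions}

The use of the measures of compact open sets in the solvable case goes back to Cooper's appendix to \cite{FM98} and to Dymarz \cite{Dym10}.

\begin{proof}[Proof that \ref{item:map} implies \ref{item:match}]
Let $\beta\colon P\to P'$ be the induced bijection. It is a quasiisometry, because distance in $P$ is Hausdorff distance between lines.

In the $\R$--coordinates, the restriction of the given map to a line $m$ is a function $f_m\colon\R\to\R$. Any two of these functions differ by a bounded amount. So
\[\kappa:=\limsup_{t\to\infty}f_m(t)/t\]
is independent of $m$. The restrictions to lines are uniform quasiisometries for arc length. Hence $s'(\beta m)/s(m)$ is within a uniform factor of $\kappa$. It equals $\kappa$ when $m$ is rigid, since the slope is then $1$. This proves condition \eqref{item:labels}, and shows that $\beta(P_\lambda)=P'_{\kappa\lambda}$.

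The five types are distinguished by the number of ends of $Y$, the boundedness of $\log s$, and the amenability of $C$. All three are preserved. In the solvable case $n$ and $n'$ have a common power $N$, by \cite{FM98}. This proves condition \eqref{item:type}.

For cyclic cylinders, condition \eqref{item:weights} says that $|P_\lambda|=|P'_{\kappa\lambda}|$, which is true. For Euclidean cylinders, $\beta$ takes the lines in a long interval of $Y$ to the lines in an interval of $Y'$, with boundedly many exceptions. So the ratios of the densities of the labels are preserved, which is condition \eqref{item:weights}.

Suppose the cylinders are solvable. Then $A=A'=\Z[1/n]$ and $\Q_n=\Q_{n'}$. The map $\beta$ induces a homeomorphism between the spaces of ends of $Y$ and $Y'$. Since $\beta$ changes scales by a bounded factor, this restricts to a homeomorphism $\phi$ of $\Q_n$, the set of ends along which the scale tends to infinity.

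Let $U\subset\Q_n$ be nonempty, compact and open. With finitely many exceptions, the ball of $m$ lies in $U$ if and only if the ball of $\beta m$ lies in $\phi(U)$. Let $\lambda$ be a rigid label. For large $k$ no exceptional line has label $N^k\lambda$, and \eqref{eq:count} applies to this label in $U$ and to $N^k\kappa\lambda$ in $\phi(U)$. After canceling $N^k$ we get
\[\omega(\lambda)\,\mu(U)=\omega'(\kappa\lambda)\,\mu(\phi(U)).\]
Thus $u:=\omega'(\kappa\lambda)/\omega(\lambda)=\mu(U)/\mu(\phi(U))$ depends on neither $\lambda$ nor $U$. As $U$ varies, both $\mu(U)$ and $\mu(\phi(U))$ range over all positive elements of $\Z[1/n]$. Therefore $uA=A'$. If there are no rigid labels, take $u=1$.
\end{proof}

\subsection{Constructions}

\begin{proof}[Proof that \ref{item:match} implies \ref{item:map}]
It suffices to find a bijective quasiisometry $\beta\colon P\to P'$ such that $\beta(P_\lambda)=P'_{\kappa\lambda}$ for all $\lambda$, and such that $s'(\beta m)/s(m)$ is bounded away from $0$ and $\infty$. Indeed, the labels of $\ell$ and $\ell'$ correspond, so after exchanging two values of $\beta$ we may assume $\beta\ell=\ell'$. Then
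\[P\times\R\to P'\times\R,\qquad(m,t)\mapsto(\beta m,\kappa t)\]
and its inverse are Lipschitz. This map is affine. Its slope on $m$ is $\kappa s(m)/s'(\beta m)$, which is $1$ when $m$ is rigid.

\emph{Cyclic cylinders.} The finite sets $P_\lambda$ and $P'_{\kappa\lambda}$ have the same size, by Section~\ref{sec:count}.

\emph{Euclidean cylinders.} The densities of the labels are proportional. So there is a linear map $Y\to Y'$ that takes each $P_\lambda$ to a periodic set of the same density as $P'_{\kappa\lambda}$. Matching these two sets in order moves points a bounded distance, and there are finitely many labels.

\emph{Solvable cylinders.} Now $u$ is a positive unit of $\Z[1/n]$. Multiplication by $u$ is an automorphism of the additive group $\Q_n$, and $\mu(uU)=\mu(U)/u$. Let $N$ be a common power of $n$ and $n'$. The balls $b+N^k\Z_n$ are coarsely dense in both $Y$ and $Y'$. There is $c$ with $N^c\Z_n\subset u\Z_n\subset N^{-c}\Z_n$. Hence multiplication by $u$ induces a quasiisometry $f\colon Y\to Y'$ that changes the sizes of balls by a bounded factor.

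Let $\lambda$ be a rigid label. Partition $\Q_n$ into balls $U$ of equal size, large enough that \eqref{eq:count} applies to $P_\lambda$ in $U$ and to $P'_{\kappa\lambda}$ in $uU$. They need only be a uniform factor larger than the balls of $P_\lambda$. The two counts are equal, because
\[\omega'(\kappa\lambda)\,\mu(uU)=\omega(\lambda)\,\mu(U).\]
Match the two finite sets arbitrarily, for each $U$. This defines $\beta$ on rigid lines, uniformly close to $f$.

For a hanging label, $P_\lambda$ and $P'_\lambda$ are coarsely dense in regular trees of degree at least $3$, so they expand. Lemma~\ref{lem:hall} gives a bijection between them close to $f$. The resulting $\beta$ is at bounded distance from $f$, so it is a quasiisometry that changes scales by a bounded factor.

\emph{Product and warped cylinders.} We first choose a space $M$ of heights. If there are no rigid lines, let $M\subset\R$ be the linear span of $\log\Delta(H)$. It is the same for both cylinders, since they have the same type. If there are rigid lines, then their scales in $P$ form a nonempty set that is a finite union of cosets of $\Delta(H)$, and also of $\Delta(H')$. So these finitely generated subgroups of $\Q_{>0}$ are commensurable, and we let
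\[M:=\Delta(H)\otimes\R=\Delta(H')\otimes\R.\]
In both cases $\Delta$ gives a homomorphism $\delta\colon H\to M$ with cocompact image that vanishes on vertex stabilizers. Choose $h\colon Y\to M$ with $h(gy)=h(y)+\delta(g)$, and define $h'$ likewise. These maps are Lipschitz. There is one linear functional on $M$ that recovers $\log s$ from $h$ and $\log s'$ from $h'$, up to bounded error.

We claim that $(Y,h)$ is folded. The group $H$ acts minimally on $Y$ with no invariant end or pair of ends. Its normal subgroup $\ker\Delta$ contains the commutator subgroup of a Schottky subgroup, so it also has these properties. Hence the pairs of endpoints of its hyperbolic elements are dense in $\partial Y\times\partial Y$, and it can move any half-tree into any other. Every half-tree $B$ contains two disjoint half-trees. So for each $g\in H$, it contains two disjoint translates of $gB$ of height $h(B)+\delta(g)$. There are finitely many orbits of half-trees, so if $g$ lies in a fixed finite set then the translates can be found at bounded depth. Taking $g=1$ gives \ref{item:split}. For \ref{item:steer}, iterate along a word in the generators of $H$ whose partial sums in $M$ follow the given segment. The same argument applies to $(Y',h')$.

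Let $f\colon Y\to Y'$ be given by Lemma~\ref{lem:folded}. For hanging labels, apply Lemma~\ref{lem:hall} as before. The rigid labels form finitely many orbits under $\Delta(H)\cap\Delta(H')$, which is a lattice in $M$. Assign a point $x_\lambda\in M$ to each rigid label, equivariantly for this lattice. Then $h$ on $P_\lambda$ and $h'$ on $P'_{\kappa\lambda}$ are uniformly close to $x_\lambda$.

Conversely, for each $D$, the pairs $(y,\lambda)$ with $\|h(y)-x_\lambda\|\leq D$ form finitely many orbits under a finite index subgroup of $H$. So for such pairs the distance from $y$ to $P_\lambda$ is bounded in terms of $D$. The same holds in $Y'$. It follows that $f(P_\lambda)$ is uniformly Hausdorff close to $P'_{\kappa\lambda}$. Iterating \ref{item:split}, it also follows that these sets expand, with uniform constants. Lemma~\ref{lem:hall} now gives bijections $P_\lambda\to P'_{\kappa\lambda}$ uniformly close to $f$. Since $f$ preserves heights up to bounded error, the resulting $\beta$ changes scales by a bounded factor.
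\end{proof}

\section{The classification}\label{sec:proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $G$ and $G'$ are quasiisometric. Give two lines the same color if some quasiisometry between the groups containing them takes one to the other. This is a coloring, every quasiisometry preserves it, and some color occurs in both groups. Suppose $\ell$ and $\ell'$ have the same color, and take a quasiisometry sending $\ell$ to $\ell'$. By Theorem~\ref{thm:jsj} it induces color preserving marked quasiisometries between vertex spaces. By Theorem~\ref{thm:rigid} and the discussion preceding it, $\ell$ and $\ell'$ have matching free vertices, and the slope on every rigid line is $1$. By Proposition~\ref{prop:cylinders} they have matching profiles. So the coloring is compatible.

Conversely, fix a compatible coloring. As in \cite{CM17} and \cite[Section~2.4]{CDEK25}, we keep the constants uniform by using translates of finitely many base maps.

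For each pair consisting of an orbit of lines of $G$ and an orbit of lines of $G'$ of the same color, choose representatives and an affine map of their cylinders as in Proposition~\ref{prop:cylinders}. If the color is rigid, also choose an isometry of models as in Definition~\ref{def:free}. Translating by $G$ and $G'$ gives such maps for every pair $(m,m')$ of equally colored lines. Their constants are uniform, and all their slopes lie in some interval $[1/L,L]$. Let $\sigma(m,m')$ be the slope on $m$ of the cylinder map of $(m,m')$. It is $1$ if $m$ is rigid. After composition with a power of $z_{m'}$, each of these maps can be made to agree on $m$, up to uniform error, with any given affine map $m\to m'$ of the same slope.

Start with the cylinder map of one equally colored pair. Extend outward in $T$, defining an isomorphism $T\to T'$ and the maps of vertex spaces together. At each step the previous vertex supplies an affine map between equally colored lines $m$ and $m'$, which we must extend over the next vertex.
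\begin{itemize}
\item If the next vertex is rigid, then the slope is $1$. Use the isometry of models.
\item If it is hanging, use Lemma~\ref{lem:surface}, with the slopes $\sigma$ prescribed on its other lines.
\item If it is a cylinder vertex, then the slope is $\sigma(m,m')$, by the previous two cases. Use the cylinder map of $(m,m')$.
\end{itemize}
Each new map induces a bijection of incident edges, and supplies an affine map between equally colored lines on each of them. So the induction continues and exhausts both trees. The constants at each step do not depend on earlier steps. Proposition~\ref{prop:glue} shows that $G$ and $G'$ are quasiisometric.
\end{proof}

\begin{corollary}\label{cor:refine}
Start from the coloring with the two colors `rigid' and `hanging'. Refine it repeatedly, keeping two lines in the same class if they have matching profiles and matching free vertices for the current coloring. The process stabilizes, and $G$ and $G'$ are quasiisometric if and only if some color of the final coloring occurs in both groups.
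\end{corollary}

\begin{proof}
Matching is an equivalence relation, and there are finitely many orbits, so the process stabilizes. If a final color occurs in both groups then the final coloring is compatible. Conversely, the first paragraph of the previous proof shows, by induction, that every quasiisometry preserves each of the successive colorings.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Since $a^p$ and $a^r$ are conjugate and $p<r$, the element $a$ is elliptic in every action on a tree. The group $G(p,r,q)$ is one-ended, because $\BS(p,r)$ is one-ended and $F$ has no free splitting relative to $w$. In the first case $F$ has no cyclic splitting relative to $w$, and in the second it is hanging. So the given amalgam, refined by the HNN splitting of $\BS(p,r)$, is a JSJ decomposition. Its tree of cylinders is the Bass--Serre tree of the amalgam. There are two orbits of lines, corresponding to $w$ and $w^{-1}$.

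For any line $\ell$, the set $P(\ell)$ is a single orbit of $\BS(p,r)$, so it has one color in every coloring. Its set of scales is $(r/p)^\Z$. The cylinder is solvable if $p=1$ and warped otherwise.

In the first case all lines are rigid, so $\kappa=1$ and the labels can correspond only if $r/p=r'/p'$. Suppose $p=1$, and let $\alpha$ be the translation length of $a$. Then $A=\Z[1/r]\,\alpha$, and the label of scale $r^k$ has weight $r^kq\alpha$. So condition \eqref{item:weights} says that $q/q'$ is a unit of $\Z[1/r]$. In the second case there is a single label, which is not weighted, so only condition \eqref{item:type} remains. By \cite{FM98,Why01}, it says that the two Baumslag--Solitar groups are quasiisometric.

This shows that the stated conditions are necessary. When they hold, coloring the lines of both groups by $w$ and $w^{-1}$ is compatible, since the identity map of $F$ matches the free vertices.
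\end{proof}

\section{Further questions}

\begin{question}
Corollary~\ref{cor:refine} is a finite procedure whose input is the two JSJ decompositions together with the models of their rigid vertices. We have not considered how to compute this input, or how to compare colored models, starting from presentations. What is the complexity of the quasiisometry problem for $\class$?
\end{question}

\begin{question}
Suppose all free vertices are rigid and all cylinders are amenable. Does quasiisometry imply commensurability? If there are no solvable cylinders then it does, by \cite{SW22}.
\end{question}

\begin{question}
If the vertex groups may be free or free abelian, then a cylinder can contain lines in several directions. What should replace the profile?
\end{question}

\end{document}
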